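\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\Def}{\operatorname{Def}}
\title{\bf Mean-field critical percolation on transitive graphs\\ of superpolynomial growth}
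\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is a universal constant $d_0$ such that Bernoulli bond percolation satisfies the triangle condition on every transitive graph whose volume growth has dimension larger than $d_0$. This includes every transitive graph of superpolynomial growth, amenable or not. For unimodular graphs in this class, the critical cluster of the root satisfies
\[
\bP_{p_c}(|K_o|\ge n)\le Cn^{-1/2},
\]
where $C$ depends only on the degree. The exponent is optimal. It follows that the critical probabilities of two such graphs with isomorphic balls of radius $R$ differ by $O(1/R)$. The proof combines the structure theory of approximate groups with two new inequalities for connection probabilities, which hold on every graph.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite, simple graph. We assume that $G$ is \textbf{transitive} and fix a root $o$. In \textbf{Bernoulli bond percolation}, whose law we denote by $\bP_p$, the edges are open independently with probability $p$. We write $K_x$ for the open cluster of $x$, and set
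\[
\tau_p(x,y)=\bP_p(x\lr y),\qquad \chi_p=\sum_x\tau_p(o,x),\qquad \nabla_p=\sum_{x,y}\tau_p(o,x)\tau_p(x,y)\tau_p(y,o).
\]
The \textbf{critical probability} $p_c$ is the threshold for the existence of an infinite cluster, and $\chi_p<\infty$ for all $p<p_c$ \cite{AB,DCT}. The \textbf{triangle condition} $\nabla_{p_c}<\infty$ implies that the main critical exponents take the same values as on a tree \cite{AN,BA}. Whether it holds is expected to depend only on the \textbf{dimension}
\[
\dim G=\limsup_{r\to\infty}\frac{\log|B(o,r)|}{\log r}\in[1,\infty].
\]

\begin{conjecture}[Folklore]\label{conj}
If $G$ is transitive and $\dim G>6$, then $\nabla_{p_c}<\infty$ and $\bP_{p_c}(|K_o|\ge n)=O(n^{-1/2})$.
\end{conjecture}

We prove this conjecture with $6$ replaced by a larger universal constant.

\begin{theorem}\label{thm:main}
There is a universal constant $d_0<\infty$ with the following property. For every $M<\infty$ there is $C=C(M)$ such that every unimodular transitive graph $G$ with degree at most $M$ and $\dim G>d_0$ satisfies
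\[
\nabla_{p_c}\le C,\qquad \chi_p\le\frac{C}{p_c-p}\quad(p<p_c),\qquad \bP_{p_c}(|K_o|\ge n)\le\frac{C}{\sqrt n}\quad(n\ge1).
\]
\end{theorem}

The exponent $1/2$ cannot be increased on any transitive graph \cite{AB}. Unimodularity is recalled in Section~\ref{sec:groups}; it holds for all Cayley graphs and all amenable transitive graphs. Nonunimodular transitive graphs satisfy the triangle condition by a theorem of Hutchcroft \cite{HutNonuni}, so the condition holds on \emph{every} transitive graph of dimension larger than $d_0$.

Since the constants are uniform, we also obtain a rate of convergence in Schramm's locality problem. Let $R(G_1,G_2)$ be the largest radius at which the rooted balls of $G_1$ and $G_2$ are isomorphic.

\begin{corollary}\label{cor:locality}
For every $M<\infty$ there is $C=C(M)$ such that any two unimodular transitive graphs $G_1,G_2$ of degree at most $M$ and dimension larger than $d_0$ satisfy
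\[
|p_c(G_1)-p_c(G_2)|\le \frac{C}{R(G_1,G_2)}.
\]
\end{corollary}

Our starting point is the work of Hutchcroft \cite{HutLoc}, who proved locality of $p_c$ under uniform exponential growth. For unimodular graphs of degree at most $M$ and exponential growth rate at least $g>1$, he obtained the bounds $Cn^{-\delta}$ for the critical volume tail and $CR^{-\delta}$ for the difference of critical probabilities. Both $C$ and $\delta$ depend on $g$ and $M$, and the method does not give an exponent above $1/6$. Theorem~\ref{thm:main} reaches the exponent $1/2$ conjectured there, weakens the growth hypothesis to a polynomial one, and removes the dependence on $g$.

Much has been proved since. Hermon and Hutchcroft \cite{HH} extended the method of \cite{HutLoc} to certain groups of intermediate growth. Locality was proved for polynomial growth by Contreras, Martineau and Tassion \cite{CMT}, and in general by Easo and Hutchcroft \cite{EH}. A recent preprint of OpenAI \cite{OAIcrit} shows that there is no infinite critical cluster on any quasi-transitive graph with $p_c<1$. These general theorems do not identify critical exponents. The triangle condition was known for high-dimensional Euclidean lattices \cite{HS,FH} and for several classes of nonamenable graphs \cite{Sch,HutNonuni,HutHyp}. The strongest previous result in our direction is a second preprint of OpenAI \cite{OAInon}, which proves it for all nonamenable quasi-transitive graphs, with constants depending on the graph. That proof uses the spectral gap of the random walk. To our knowledge, Theorem~\ref{thm:main} is new for amenable groups of exponential growth, such as the lamplighter group, and for groups of intermediate growth. We do not use the results of \cite{EH,OAIcrit,OAInon}.

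We deduce Theorem~\ref{thm:main} from the following bound on the level sets of the critical two-point function.

\begin{theorem}\label{thm:levels}
For every $\alpha\in(1,2)$ there is $d(\alpha)<\infty$ with the following property. For every $M<\infty$ there is $C=C(\alpha,M)$ such that every unimodular transitive graph $G$ with degree at most $M$ and $\dim G>d(\alpha)$ satisfies
\[
\bigl|\{x:\tau_{p_c}(o,x)\ge s\}\bigr|\le Cs^{-\alpha}\qquad\text{for all }0<s\le1.
\]
\end{theorem}

In particular, if $\dim G=\infty$ then $\tau_{p_c}(o,\cdot)\in\ell^q(V)$ for every $q>1$. This range is optimal, since $\chi_{p_c}=\infty$.

\medskip\noindent\textbf{Proof sketch.}
Take $p<p_c$ and consider the level set of $\tau_p(o,\cdot)$ that is worst for the claimed bound. Inequality \eqref{eq:A} below shows that two typical points of this set are about as likely to be connected to each other as to $o$. The set therefore has large multiplicative energy, and a positive proportion $A$ of it lies in one orbit of an essentially nilpotent subgroup. In high dimension this subgroup has infinite index, so a bounded number of random walk steps suffices to leave $A$.

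Inequality \eqref{eq:B} then shows that a connection between points of $A$ is rarely blocked by a connection starting a bounded distance away from $A$. We can thus join the two at bounded cost. Moreover, the junction can be located from the resulting configuration: it is the place where the pivotal edges stop being concentrated near $A$. Joining is therefore almost injective, and unless the claimed bound holds it produces more connections than there are.

\subsection{Two inequalities for connection probabilities}

The next theorem needs neither transitivity nor a common value for the edge probabilities. Define the \textbf{deficit} in the BK inequality by
\[
\Def(x,a;y,z)=\tau(x,a)\tau(y,z)-\bP(x\lr a,\ y\lr z,\ x\nlr y).
\]

\begin{theorem}\label{thm:ineq}
Consider independent bond percolation, with arbitrary edge probabilities, on a countable locally finite graph. For all vertices $x,y,a,z$ and all finitely supported $w:V\to[0,\infty)$,
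\begin{align}
\Bigl(\sum_u w(u)\tau(x,u)\tau(u,y)\Bigr)^2&\le 2^{15}\,\tau(x,y)\sum_{u,v}w(u)w(v)\tau(x,u)\tau(u,v)\tau(v,y),\label{eq:A}\\
\Def(x,a;y,z)&\le 40\sqrt{\tau(x,a)\tau(y,a)\,\tau(x,z)\tau(y,z)}.\label{eq:B}
\end{align}
\end{theorem}

The closest earlier result is Gladkov's three-point inequality \cite{Gla}, which is the case $a=x$ of \eqref{eq:B} with the better constant $\sqrt8$. We take from his work the use of depth-first search, the decision-tree BK inequality, and the first upper bound of Lemma~\ref{lem:upper}. The main new ingredient is a matching lower bound, Lemma~\ref{lem:lower}. Together the two bounds give a random function whose mean at $u$, given $x\lr y$, is comparable to $\tau(x,u)\tau(u,y)/\tau(x,y)$. For the Ising model, the switching lemma supplies such a function, namely the indicator of a double random current cluster \cite{Aiz}.

\section{Unimodularity and approximate groups}\label{sec:groups}

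With the topology of pointwise convergence, $\Gamma=\operatorname{Aut}(G)$ is a totally disconnected locally compact group, and the stabilizers $\Gamma_x$ are compact and open. The graph $G$ is \textbf{unimodular} if left Haar measure $\mu$ on $\Gamma$ is also right-invariant, and hence invariant under inversion. We assume this throughout the section, and normalize $\mu$ so that
\begin{equation}\label{eq:haar}
\mu\{g:gx=y\}=1\qquad\text{for all }x,y\in V.
\end{equation}
The \textbf{mass-transport principle} then holds: $\sum_xF(o,x)=\sum_xF(x,o)$ for every $\Gamma$-invariant $F:V^2\to[0,\infty]$.

A \textbf{$k$-approximate subgroup} is a symmetric set $\Lambda$ containing the identity such that $\Lambda^2$ is covered by $k$ left translates of $\Lambda$. We use three known theorems. In each, $k'$ depends only on $k$.
\begin{enumerate}[label=(\roman*)]
\item (The Balog--Szemer\'edi--Gowers theorem, in the form of Tao \cite[Theorem 5.4]{Tao}.) Let $S$ be a nonempty open precompact subset of a unimodular locally compact group, with $\|\one_S*\one_S\|_2^2\ge\mu(S)^3/k$. Then there are an open precompact $k'$-approximate subgroup $\Lambda$ and an element $g$ with $\mu(S\cap g\Lambda)\ge\mu(S)/k'$.
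\item (Carolino \cite{Car}; see also \cite{TT}.) An open precompact $k$-approximate subgroup of a locally compact group is covered by $k'$ left cosets of an open subgroup $L_0$ that has a compact normal subgroup $N_0$ for which $L_0/N_0$ is a Lie group.
\item (Breuillard, Green and Tao \cite[Theorem 1.6]{BGT}.) A finite $k$-approximate subgroup is covered by $k'$ left cosets of a subgroup that has a finite normal subgroup with nilpotent quotient of rank and step at most $k'$.
\end{enumerate}

\begin{lemma}\label{lem:structure}
For every $k$ there are $\eta>0$ and $d<\infty$ such that the following holds whenever $\dim G>d$. If $S\subset\Gamma$ is nonempty, compact and open, and $\|\one_S*\one_S\|_2^2\ge\mu(S)^3/k$, then there are an open subgroup $L$ of infinite index and $g\in\Gamma$ with $\mu(S\cap gL)\ge\eta\mu(S)$.
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded in terms of $k$. Take $\Lambda$ from (i), and then $L_0,N_0$ from (ii). The Lie group $L_0/N_0$ is totally disconnected, hence discrete. If a translate $h\Lambda$ meets $L_0$ at a point $h'$, then $h\Lambda\cap L_0\subset h'(\Lambda^2\cap L_0)$. It follows that $\Lambda^2\cap L_0$ is an approximate subgroup with bounded parameter, and that boundedly many of its left translates cover $\Lambda$.

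Apply (iii) to the image of $\Lambda^2\cap L_0$ in $L_0/N_0$, which is finite, and pull back. We obtain an open subgroup $L$, boundedly many left cosets of which cover $\Lambda$. It has a compact open normal subgroup $N_1$ such that $L/N_1$ is nilpotent of bounded rank and step. One left coset of $L$ contains a proportion of $S$ that is bounded below. If $L$ has finite index, then $G$ is quasi-isometric to a Cayley graph of $L/N_1$ by the Milnor--\v Svarc lemma, and so $\dim G$ is bounded. Take $d$ to be this bound.
\end{proof}

Let $P$ be the transition matrix of the lazy simple random walk on $G$.

\begin{lemma}\label{lem:walk}
For all $\eta>0$ and $M,m\ge1$ there is an integer $R\geq1$ such that the following holds. If $G$ has degree at most $M$ and $L$ is an open subgroup of infinite index with $\mu(L_o)\ge\eta$, then $P^R\one_{Lo}\le1/m$ everywhere.
\end{lemma}

\begin{proof}
An open subgroup with finitely many orbits on $V$ has finite index, so $L$ has infinitely many orbits. The walk projects to a Markov chain on these orbits. Put $\pi(Lv)=1/\mu(L_v)$, so that $\pi\ge1$ and $\pi(Lo)\le1/\eta$. Computing $\mu\{g\in L:v\sim gv'\}=\mu\{g\in L:v'\sim gv\}$ in two ways shows that the chain is reversible with respect to $\pi$. Adjacent orbits have conductance at least $1/2M$.

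Let $f=P^R\one_{Lo}$. The spectrum of the chain lies in $[0,1]$, so $\langle f,(I-P)f\rangle_\pi\le\pi(Lo)/(2R+1)$. Hence $f$ changes by at most $\sqrt{M/\eta R}$ between adjacent orbits. Suppose that $f>1/m$ somewhere. If $R$ is large enough in terms of $\eta,M,m$, then $f>1/2m$ along a self-avoiding path of more than $2m/\eta$ orbits. This contradicts $\sum\pi f=\pi(Lo)\le1/\eta$.
\end{proof}

\section{Proof of the two inequalities}

By exhaustion, it suffices to prove Theorem~\ref{thm:ineq} for finite graphs. Replace each vertex by a suitable tree of edges that are open with probability one. This preserves all connection events, and lets us assume that every degree is at most three. It also lets us assume that $x,y,a,z$ are distinct leaves, and that $w$ is supported on leaves other than $x$ and $y$. Below, $a,u,v,z$ always denote leaves other than $x$ and $y$.

Explore the configuration $\omega$ by depth-first search from $x$. On first visiting a vertex, order its onward edges, of which there are at most two, by an independent fair coin. Treat these edges in turn. If the other endpoint is still unvisited, query the edge; if it is open, search from that endpoint before continuing. Let $v_1=x,v_2,\dots$ be the vertices of $K_x$ in order of visit, and put $W_i=V\setminus\{v_1,\dots,v_i\}$. Let $\cF_i$ be the record of the search at the moment $v_i$ is visited, before its coin is tossed. At that moment no edge with both endpoints in $W_{i-1}$ has been queried.

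Let $\cF$ be the record at the moment $y$ is visited, or at the end if $x\nlr y$. On the event $x\lr y$, the search tree contains a path $\gamma=(\gamma_0,\dots,\gamma_n)$ from $x$ to $y$. Call $u$ \textbf{alive} if $x\lr y$, $x\lr u$, and $u$ is unvisited when $y$ is visited. Equivalently, $u$ is unvisited at that moment and is \textbf{attached} to some $\gamma_j$ by an open path whose other vertices are also unvisited. Such a path uses no queried edge. Define
\[
q(u)=\bP(u\text{ is alive}\mid\cF),
\]
which vanishes when $x\nlr y$. We write $\|\cdot\|$ for the $L^2(\bP)$ norm.

\begin{lemma}\label{lem:upper}
We have $\|q(u)\|^2\le4\tau(x,u)\tau(u,y)$ and
\[
\bE\bigl[q(u)^2q(v)^2\bigr]\le256\,\tau(u,v)\bigl[\tau(x,u)\tau(v,y)+\tau(x,v)\tau(u,y)\bigr].
\]
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_k$ be conditionally independent samples of $\omega$ given $\cF$, and fix pairs of vertices $(a_j,b_j)$. We first recall the decision-tree BK inequality \cite[Section 4]{Gla}, with a proof for $k$ copies:
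\begin{equation}\label{eq:BK}
\bP\left(\begin{array}{c}\text{there are $\omega_j$-open paths from $a_j$ to $b_j$, $1\le j\le k$,}\\ \text{no two of which share a queried edge}\end{array}\right)\le\prod_{j=1}^k\tau(a_j,b_j).
\end{equation}
Fix all the coins. Let $\pi_i$ be the corresponding probability when only the first $i$ queried edges are common to the copies and subject to the restriction, all other edges being independent between copies. Then $\pi_0$ is the right-hand side. Condition on the first $i$ queries, which determine the next queried edge $e$, and on the states of all edges other than $e$. If the event for $\pi_{i+1}$ can be realized without $e$, then so can the event for $\pi_i$. If it can be realized only by using $e$, in one copy, then its conditional probability is $\bP(e\text{ is open})$, and that of the event for $\pi_i$ is at least as large. Thus $\pi_{i+1}\le\pi_i$, which proves \eqref{eq:BK}.

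For an interval $J$, let $q_J(u)$ be the conditional probability given $\cF$ that $u$ is attached to some $\gamma_j$ with $j\in J$. By the union bound, every interval $J=[j_0,j_1]$ has a \emph{median} $j$, meaning that $q_{[j_0,j]}(u)$ and $q_{[j,j_1]}(u)$ are both at least $q_J(u)/2$. Let $i_u$ be a median of $[0,n]$ for $u$. With conditional probability at least $q(u)^2/4$, the vertex $u$ is attached to $[0,i_u]$ in $\omega_1$ and to $[i_u,n]$ in $\omega_2$. This gives paths from $x$ to $u$ and from $u$ to $y$ as in \eqref{eq:BK}, proving the first bound.

For the second bound, consider the event $i_u\le i_v$. Take a median $j_u$ of $[0,i_u]$ for $u$ and a median $j_v$ of $[i_v,n]$ for $v$. Require that
\begin{itemize}[nosep]
\item in $\omega_1$, $u$ is attached to $[0,j_u]$;
\item in $\omega_2$, $u$ is attached to $[j_u,i_u]$ and $v$ is attached to $[i_v,j_v]$;
\item in $\omega_3$, $v$ is attached to $[j_v,n]$.
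\end{itemize}
By Harris's inequality in $\omega_2$, this has conditional probability at least $q(u)^2q(v)^2/256$. It gives paths from $x$ to $u$, from $u$ to $v$ and from $v$ to $y$ that use edge-disjoint parts of $\gamma$. Apply \eqref{eq:BK}, and treat the event $i_v<i_u$ symmetrically.
\end{proof}

Let $I(u)$ be the index $i$, if there is one, such that $u$ and $y$ are connected in $\omega$ within $W_{i-1}$ but not within $W_i$. Otherwise set $I(u)=\infty$. If $x\lr u\lr y$ then $I(u)<\infty$. If $I(u)=i<\infty$, then $v_i$ is not a leaf, and its two onward edges are open. They lead to distinct clusters of $\omega$ restricted to $W_i$, which we call the $u$-side and the $y$-side. The search exhausts one side before entering the other, and $v_i\in\gamma$. Call $u$ \textbf{lucky} if $I(u)<\infty$ and the $y$-side is taken first. A lucky vertex is alive. Given $\omega$ and the record $\cF_{I(u)}$, the vertex $u$ is lucky with probability $1/2$.

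Write $h_i(a)=\bP(x\lr a\mid\cF_i)$, and write $\tau^W$ for connection probabilities within $W$, taken to be zero if an endpoint is outside $W$. Conditioning on $K_x$ and telescoping gives
\begin{align}
\Def(x,a;y,u)&=\bE\Bigl[\one(x\lr a)\bigl(\tau(u,y)-\tau^{V\setminus K_x}(u,y)\bigr)\Bigr]\notag\\
&=\bE\sum_{i\le|K_x|}h_i(a)\bigl(\tau^{W_{i-1}}(u,y)-\tau^{W_i}(u,y)\bigr)
=\bE\bigl[h_{I(u)}(a);\,I(u)<\infty\bigr].\label{eq:identity}
\end{align}
The last step holds because the difference in the sum equals $\bP(I(u)=i\mid\cF_i)$.

\begin{lemma}\label{lem:lower}
We have
\begin{equation}\label{eq:doob}
\bE\bigl[h_{I(u)}(a);\,I(u)<\infty,\ a\in W_{I(u)}\bigr]\le8\|q(a)\|\,\|q(u)\|.
\end{equation}
In particular, $\tau(x,u)\tau(u,y)\le8\|q(u)\|^2$.
\end{lemma}

\begin{proof}
We may assume that $\tau(x,y)>0$. On the event $x\lr y$, let $\cH_k$ be the record at the moment $\gamma_{k\wedge n}$ is visited. This is a filtration contained in $\cF$. Let $q^*(a)=\max_k\bE[q(a)\mid\cH_k,\,x\lr y]$ on this event, and $q^*(a)=0$ elsewhere. Doob's inequality gives $\|q^*(a)\|\le2\|q(a)\|$. We claim that
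\begin{equation}\label{eq:claim}
h_i(a)\le2q^*(a)\qquad\text{whenever }v_i\in\gamma\text{ and }a\in W_i.
\end{equation}

Fix a value of $\cF_i$ with $y\in W_{i-1}$ and $a\in W_i$. Then $v_i\in\gamma$ if and only if $v_i$ is connected to $y$ within $W_{i-1}$. Call this increasing event $E_i$. Fixing $\cF_i$ and requiring $E_i$ amounts to fixing a value of $\cH_k$, where $k$ is the depth of $v_i$.

Suppose that $E_i$ holds and $x\lr a$. If $a$ is connected to $y$ within $W_{i-1}$, then $i\le I(a)<\infty$, and $a$ is lucky with conditional probability $1/2$. If not, then $a$ is alive, because the search finds $y$ without leaving the cluster of $v_i$ in $W_{i-1}$. By Harris's inequality for the unqueried edges,
\[
\bP(a\text{ is alive}\mid\cF_i,E_i)\ge\tfrac12\bP(x\lr a\mid\cF_i,E_i)\ge\tfrac12h_i(a).
\]
This proves \eqref{eq:claim}.

Restricting the left-hand side of \eqref{eq:doob} to the event that $u$ is lucky halves it. By \eqref{eq:claim}, it is therefore at most
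\[
4\bE[q^*(a);\,u\text{ is alive}]=4\bE[q^*(a)q(u)]\le8\|q(a)\|\,\|q(u)\|.
\]
For the final assertion take $a=u$ in \eqref{eq:identity}. We have $u\in W_{I(u)}$ whenever $I(u)<\infty$, and $\Def(x,u;y,u)=\tau(x,u)\tau(u,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Let $Z=\sum_uw(u)q(u)^2$. Since $Z$ vanishes when $x\nlr y$, we have $(\bE Z)^2\le\tau(x,y)\bE Z^2$. Bounding $\bE Z$ below by Lemma~\ref{lem:lower} and $\bE Z^2$ above by Lemma~\ref{lem:upper} gives \eqref{eq:A}, with the constant $8^2\cdot512$.

For \eqref{eq:B}, apply \eqref{eq:identity} with $u=z$. The contribution from $a\in W_{I(z)}$ is bounded by \eqref{eq:doob}. In the remaining case, $a$ is visited before step $I(z)<\infty$. Then $I(a)<I(z)$, the vertex $z$ is on the $y$-side at step $I(a)$, and $a$ is not lucky. Reversing the coin at step $I(a)$ shows that this case has probability at most
\[
\bP\bigl(a\text{ is lucky},\ z\text{ is on the $y$-side at step }I(a)\bigr).
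\]
Given this event, $z$ is also lucky with probability $1/2$. If it is, then $a$ and $z$ are attached to $\gamma$ by edge-disjoint paths. By the BK inequality conditional on $\cF$, the remaining case therefore has probability at most $2\bE[q(a)q(z)]$. In total,
\[
\Def(x,a;y,z)\le10\|q(a)\|\,\|q(z)\|,
\]
and Lemma~\ref{lem:upper} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:levels}}\label{sec:levels}

Fix $\alpha\in(1,2)$ and $M\geq2$, and put $\beta=1-1/\alpha$. Let $G$ be a unimodular transitive graph of degree at most $M$, and let $1/2M\le p<p_c$. We drop $p$ from the notation and write $Tf(x)=\sum_y\tau(x,y)f(y)$. In this section $c$ and $C$ denote positive constants depending only on $\alpha$. We often use the bound $|B(x,R)|\le M^{R+1}$.

\subsection{An extremal level set}

Let $S_s=\{x:\tau(o,x)\ge s\}$. Since $|S_s|\le\chi/s$, the function $s^\alpha|S_s|$ attains its maximum over $(0,1]$, at some point $t$. Put
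\[
N=|S_t|,\qquad\lambda=tN.
\]
Our goal is to bound $t^\alpha N=(\lambda N^{-\beta})^\alpha$ in terms of $\alpha$ and $M$.

\begin{lemma}\label{lem:profile}
Let $k\ge1$.
\begin{enumerate}[label=(\alph*)]
\item If $f:V\to[0,1]$ and $\sum f\le kN$, then $Tf\le C\lambda k^\beta$ everywhere.
\item If $|X|\le N$, then $\|T\one_X\|_2^2\le C\lambda^2N$.
\item The sum of $\tau(o,x)$ over $x\in S_{kt}$ is at most $C\lambda k^{1-\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the choice of $t$, the $j$th largest value of $\tau(o,\cdot)$ is at most $t(N/j)^{1/\alpha}$. The $j$ largest values therefore sum to at most $C\lambda(j/N)^\beta$. This gives (a), and gives (c) because $|S_{kt}|\le Nk^{-\alpha}$. By (a) and the symmetry of $T$, we have $T\one_X\le C\lambda$, and the sum of $T\one_X$ over any $j\ge N$ points is at most $C\lambda N(j/N)^\beta$. So the $j$th largest value of $T\one_X$ is at most $C\lambda\min\{1,(N/j)^{1/\alpha}\}$. Since $\alpha<2$, this gives (b).
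\end{proof}

\begin{lemma}\label{lem:A}
There is $d(\alpha)<\infty$ such that if $\dim G>d(\alpha)$, then there is a set $A\subset V$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $|A|\le N$ and $\Theta:=\sum_{u,v\in A}\tau(u,v)\ge c\lambda N$.
\item For each $m\ge1$ there is $R(m)$, depending only on $m,\alpha,M$, such that $P^{R(m)}\one_A\le1/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\subset S_t$. Apply \eqref{eq:A} with $x=o$ and $w=\one_X/\tau(o,\cdot)$, take square roots, and sum over $y$ using Cauchy--Schwarz. This gives $\chi^2|X|^2\le2^{15}\chi^2\sum_{u,v\in X}\tau(u,v)/\tau(o,v)$, and hence
\begin{equation}\label{eq:W}
\sum_{u,v\in X}\tau(u,v)\ge c_0t|X|^2,\qquad c_0=2^{-15}.
\end{equation}

Take $X=S_t$ and put $t'=c_0t/4$. Pairs with $\tau(u,v)<t'$ contribute at most $c_0tN^2/4$ to the sum. By Lemma~\ref{lem:profile}(c), the same is true of pairs with $\tau(u,v)\ge kt$, for a large $k=k(\alpha)$. Hence at least $cN^2$ pairs in $S_t\times S_t$ have $\tau(u,v)\ge t'$.

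Let $S=\{g:go\in S_t\}$ and $S'=\{g:go\in S_{t'}\}$. These are symmetric compact open subsets of $\Gamma$, with $\mu(S)=N$ and, by the choice of $t$, $\mu(S')\le CN$. We have just shown that $\int_{S'}\one_S*\one_S\,d\mu\ge cN^2$, so $\|\one_S*\one_S\|_2^2\ge cN^3$. Lemma~\ref{lem:structure} now provides $d(\alpha)$, a constant $\eta=\eta(\alpha)>0$, an open subgroup $L$ of infinite index, and an element $g$ with $\mu(S\cap gL)\ge\eta N$.

Let $X=S_t\cap gLo$. The set $S\cap gL$ is a disjoint union of $|X|$ left cosets of $L_o$, so $|X|\mu(L_o)\ge\eta N$. Thus $|X|\ge\eta N$ and $\mu(L_o)\ge\eta$. Set $A=g^{-1}X\subset Lo$. Then (a) follows from \eqref{eq:W}, and (b) from Lemma~\ref{lem:walk}.
\end{proof}

From now on assume that $\dim G>d(\alpha)$ and fix such a set $A$. Write $\varphi=T\one_A$, so that $\varphi\le C\lambda$ and $\Theta\le C\lambda|A|$. Let $D_m=P^{R(m)}$, which is a symmetric stochastic matrix of range $R(m)$. The function $f=mD_m\one_A$ takes values in $[0,1]$ and has sum at most $mN$. By Lemma~\ref{lem:profile}(a),
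\begin{equation}\label{eq:exit}
\sum_{x\in A}\sum_yD_m(x,y)\varphi(y)=\frac1m\sum_{a\in A}Tf(a)\le C\lambda Nm^{-1/\alpha}.
\end{equation}
By Cauchy--Schwarz, it follows that
\begin{equation}\label{eq:exit2}
\sum_{x\in A}\sum_yD_m(x,y)\sqrt{\varphi(x)\varphi(y)}\le C\lambda Nm^{-1/(2\alpha)}.
\end{equation}

\subsection{Arms and their pivotal edges}

An \textbf{arm} is a triple $(x,a,\omega)$ with $x,a\in A$ and $a\lr x$ in $\omega$. Let $\bQ$ be the measure on arms given by counting measure for $(x,a)$ and by $\bP$ for $\omega$. Its total mass is $\Theta$.

When $a\lr x$, let $\Piv(a,x)$ be the list of open edges that are pivotal for this connection, in order from $a$ to $x$. If $x'\in K_x$, then $\Piv(a,x)$ and $\Piv(a,x')$ have a common initial segment, and their remaining edges together make up $\Piv(x,x')$. Say that $x$ is \textbf{$(R,s)$-tight} if $|\Piv(x,x')|\le s$ for all $x'\in K_x\cap B(x,R)$.

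\begin{lemma}\label{lem:tight}
For all $R$ and $\delta>0$ there is $s=s(R,\delta,\alpha,M)$ such that
\[
\bQ(x\text{ is not }(R,s)\text{-tight})\le\delta\lambda N.
\]
\end{lemma}

\begin{proof}
Let $\zeta(n)$ be the probability that at least $n$ edges have an endpoint in $K_o$. The two-ghost inequality and the surgery argument of \cite[Corollary 1.7 and Section 4]{HutLoc} give, whenever $d(u,v)\le k$,
\[
\zeta(n)^2\le\tau(u,v)+66Mkp^{-k}(pn)^{-1/2}.
\]
Harris's inequality gives $\varphi(y)\ge\tau(x,y)\varphi(x)$. So \eqref{eq:exit} and Lemma~\ref{lem:A}(a) provide $u,v$ with $d(u,v)\le R(m)$ and $\tau(u,v)\le Cm^{-1/\alpha}$. Taking $m$ large and then $n$ large shows that $\zeta(n)\to0$ at a rate depending only on $\alpha$ and $M$.

Suppose that $a\lr x\lr x'$ and $|\Piv(x,x')|>s$. Then one of $x,x'$ begins an open path with at least $s/2$ edges, and this path is edge-disjoint from an open path joining the other to $a$. By the BK inequality, the mass to be bounded is at most
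\[
\sum_{x\in A}\ \sum_{x'\in B(x,R)}\bigl(\varphi(x)+\varphi(x')\bigr)\zeta(s/2)\le CM^{R+1}\lambda N\zeta(s/2).\qedhere
\]
\end{proof}

We will join clusters by the following standard \textbf{surgery}. Fix a geodesic from $x$ to $y$ for each pair of vertices, and suppose that $d(x,y)\le R$. Let $\omega$ satisfy $a\lr x$, $y\lr b$ and $x\nlr y$. Let $x'$ be the last vertex of the geodesic in $K_x$, and let $y'$ be the first later vertex in $K_y$. Open the segment from $x'$ to $y'$, and call its first edge $e$ the \textbf{junction}. In the new configuration, $\Piv(a,b)$ is the concatenation
\begin{equation}\label{eq:concat}
\Piv_\omega(a,x'),\quad e,\quad\text{at most $R-1$ further edges of the segment},\quad\Piv_\omega(y',b).
\end{equation}
The surgery only opens edges of a fixed path of length at most $R$. Hence an event $\mathcal A$ and its image $\mathcal A^{xy}$ satisfy
\begin{equation}\label{eq:surgery}
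\bP(\mathcal A)\le p^{-R}\,\bP(\mathcal A^{xy}).
\end{equation}

Next we introduce the statistics that will locate a junction. Fix a finite nonempty set $U\subset V$ and $\kappa\in(0,1/2]$. Write $\one_U(e)=1$ if the edge $e$ has an endpoint in $U$, in which case we say that $e$ \textbf{meets} $U$, and $\one_U(e)=0$ otherwise. For a list of edges $\sigma=(e_1,\dots,e_n)$ and $g\in\Gamma$, put
\[
\Phi(\sigma)=\max_{0\le j\le n}\sum_{i>j}\bigl(2\kappa-\one_U(e_i)\bigr),\qquad
\Psi_g(\sigma)=\max_{0\le j\le n}\sum_{i>j}\bigl(\one_{gU}(e_i)-\kappa\bigr).
\]
Each of these changes by at most one when an edge is appended to the list. Call $\sigma$ \textbf{$s$-good} if
\[
\Phi(\sigma)\le s\qquad\text{and}\qquad\mu\{g:\Psi_g(\sigma)>s\}\le|U|/\kappa^2.
\]
Thus the final segments of a good list meet $U$ often, and meet all but a bounded proportion of the translates of $U$ through any given point rarely. Call an index $i$ \textbf{bad} if $e_i$ meets $U$ and $(e_1,\dots,e_i)$ is not $0$-good.

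\begin{lemma}\label{lem:cover}
A list of $n$ edges has at most $4\kappa n$ bad indices.
\end{lemma}

\begin{proof}
We use the covering argument behind the one-sided maximal inequality. Each index $i$ with $\Phi(e_1,\dots,e_i)>0$ is the right endpoint of an interval in which the proportion of edges meeting $U$ is less than $2\kappa$. Choosing such intervals greedily from the right, we cover all these indices by disjoint intervals of this kind. So at most $2\kappa n$ of the corresponding edges meet $U$.

In the same way, for each $g$ there are at most $\kappa^{-1}\sum_i\one_{gU}(e_i)$ indices with $\Psi_g(e_1,\dots,e_i)>0$. Integrating over $g$ and using \eqref{eq:haar} gives
\[
\sum_{i=1}^n\mu\{g:\Psi_g(e_1,\dots,e_i)>0\}\le2|U|n/\kappa.
\]
At most $2\kappa n$ terms of this sum exceed $|U|/\kappa^2$.
\end{proof}

\begin{lemma}\label{lem:good}
For every $\delta>0$ there are $R_1,s_1$ and $\kappa\in(0,1/2]$, depending only on $\delta,\alpha,M$, such that the following holds. If $U=\{v:d(v,A)\le R_1\}$ and $\lambda\ge\kappa^{-1/2}$, then
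\[
\bQ\bigl(\Piv(a,x)\text{ is not $s_1$-good}\bigr)\le\delta\lambda N.
\]
\end{lemma}

\begin{proof}
For an arm and an integer $m$, define
\[
\rho=\frac1\chi\sum_{y,z}D_m(x,y)\,\tau^{V\setminus K_x}(y,z)\in[0,1].
\]
By \eqref{eq:B} and Cauchy--Schwarz, $\sum_{a\in A}\sum_z\Def(x,a;y,z)\le40\chi\sqrt{\varphi(x)\varphi(y)}$. By \eqref{eq:exit2}, we can therefore fix $m$ so that
\[
\int(1-\rho)\,d\bQ=\frac1\chi\sum_{x,a\in A}\sum_{y,z}D_m(x,y)\Def(x,a;y,z)\le\frac{\delta\lambda N}3.
\]
Put $R_1=R(m)$. Take $s$ from Lemma~\ref{lem:tight} with parameters $R_1$ and $\delta/3$, and put $s_1=s+1$. Let $\cN$ be the set of arms for which $x$ is $(R_1,s)$-tight but $\Piv(a,x)$ is not $s_1$-good. It remains to choose $\kappa$ so that $\int_\cN\rho\,d\bQ\le\delta\lambda N/3$. Below, $C_1$ denotes constants that depend on $\alpha,M,R_1$ but not on $\kappa$.

Conditioning on $K_x$, we have
\[
\chi\int_\cN\rho\,d\bQ=\sum_{x,a\in A}\sum_{y,z}D_m(x,y)\,\bP\bigl((x,a,\omega)\in\cN,\ y\lr z,\ x\nlr y\bigr).
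\]
Apply the surgery to the event on the right. The junction $e$ meets $U$. By tightness, $\Piv_\omega(a,x)$ is obtained from the list $(\Piv_\omega(a,x'),e)$ by deleting and appending at most $s_1$ edges in total at its end. The latter list is therefore not $0$-good, and by \eqref{eq:concat} the junction has a bad index in the new list $\Piv(a,z)$. Each edge is the junction for at most $M^{2R_1+2}$ pairs $(x,y)$. Let $Y_{a,z}$ be the number of bad indices in $\Piv(a,z)$. Then \eqref{eq:surgery} gives
\begin{equation}\label{eq:Y}
\chi\int_\cN\rho\,d\bQ\le C_1\sum_{a\in A}\sum_z\bE[Y_{a,z};\,a\lr z].
\end{equation}

Let $\Pi_{a,z}$ count the ordered pairs of edges in $\Piv(a,z)$ in which the second edge comes later and meets $U$. Put $\ell=\lceil\sqrt\kappa\,\lambda\rceil\le2\sqrt\kappa\,\lambda$. The edges that are followed by at least $\ell$ edges meeting $U$ form an initial segment of length at most $\Pi_{a,z}/\ell$. At most $\ell$ edges after this segment meet $U$. Applying Lemma~\ref{lem:cover} to the segment gives
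\[
Y_{a,z}\le\ell+4\kappa\Pi_{a,z}/\ell.
\]
Let $U'$ be the set of vertices within distance one of $U$. Summing over oriented edges $e=(e^-,e^+)$, the BK inequality gives
\[
\sum_{a\in A}\sum_z\bE[\Pi_{a,z};\,a\lr z]\le M\chi\sum_e\varphi(e^-)\,T\one_{U'}(e^+)\le M^2\chi\|\varphi\|_2\|T\one_{U'}\|_2\le C_1\chi\lambda^2N.
\]
In the last step we split $U'$ into at most $M^{R_1+2}$ sets of size at most $N$ and used Lemma~\ref{lem:profile}(b). The right-hand side of \eqref{eq:Y} is thus at most $C_1\sqrt\kappa\,\chi\lambda N$, and we conclude by taking $\kappa$ small.
\end{proof}

\subsection{Joining two arms}

\begin{proof}[Proof of Theorem~\ref{thm:levels}]
We choose parameters in the following order, each depending only on $\alpha$ and $M$. First choose a small $\delta>0$, and take $R_1,s_1,\kappa,U$ from Lemma~\ref{lem:good}. Next choose a large $m$, and put $D=D_m$ and $R_2=R(m)$. Finally take $s_2$ from Lemma~\ref{lem:tight} with parameters $R_2$ and $\delta$. If $\lambda<\kappa^{-1/2}$, then $t^\alpha N\le\lambda$ is already bounded, so assume that $\lambda\ge\kappa^{-1/2}$. Let $\cN$ now be the set of arms for which $x$ is not $(R_2,s_2)$-tight or $\Piv(a,x)$ is not $s_1$-good. Then $\bQ(\cN)\le2\delta\lambda N$.

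The second arm will lie in a random translate of $A$. Accordingly, define
\[
J(y,b)=\frac1{|A|}\,\mu\{g:y,b\in gA\}.
\]
By \eqref{eq:haar}, we have $0\le J\le1$, $\sum_bJ(y,b)=|A|$ and $\sum_bJ(y,b)\tau(y,b)=\Theta/|A|$. Let $\cE=\cE(x,a,y,b)$ be the event that
\begin{enumerate}[label=(\arabic*),nosep]
\item $a\lr x$, $y\lr b$ and $x\nlr y$;
\item $x$ is $(R_2,s_2)$-tight and $\Phi(\Piv(a,x))\le s_1$;
\item $y$ is $(R_2,s_2)$-tight and $\Psi_{\mathrm{id}}(\Piv(b,y))\le s_1$.
\end{enumerate}
We estimate in two ways the sum
\[
\Sigma=\sum_{x,a\in A}\sum_{y,b}D(x,y)J(y,b)\,\bP(\cE).
\]

\emph{Lower bound.} Replacing $\bP(\cE)$ by $\tau(x,a)\tau(y,b)$ would give $\Theta^2/|A|\ge c\lambda^2N$. We bound the loss caused by each of the three conditions.

For (1), inequality \eqref{eq:B}, Cauchy--Schwarz and Lemma~\ref{lem:profile}(a) give
\[
\sum_{a\in A}\sum_bJ(y,b)\Def(x,a;y,b)\le C\lambda\sqrt{\varphi(x)\varphi(y)}.
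\]
By \eqref{eq:exit2}, the loss is at most $C\lambda^2Nm^{-1/(2\alpha)}$.

For (2), condition on $K_x$. The conditional probability of $\{y\lr b,\ x\nlr y\}$ is at most $\tau(y,b)$, so the loss is at most $\bQ(\cN)\Theta/|A|\le C\delta\lambda^2N$.

For (3), condition instead on $K_y$ and sum over $a$, using $\varphi\le C\lambda$. Write $(y,b)=(gy_0,gb_0)$ with $y_0,b_0\in A$, and use the invariance of $\bP$. The loss is at most
\[
\frac{C\lambda}{|A|}\iint(D\one_A)(gy_0)\,\one\Bigl(y_0\text{ is not tight, or }\Psi_{g^{-1}}(\Piv(b_0,y_0))>s_1\Bigr)\,d\mu(g)\,d\bQ(y_0,b_0,\omega).
\]
For an arm in $\cN$, the inner integral is at most $\sum_yD\one_A(y)=|A|$. For any other arm it is at most $|U|/(m\kappa^2)$, by goodness, the inversion-invariance of $\mu$, and the bound $D\one_A\le1/m$. Since $|U|\le M^{R_1+1}|A|$, the loss is at most $C\lambda^2N(\delta+M^{R_1+1}/(m\kappa^2))$.

Taking $\delta$ small and then $m$ large, we obtain
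\begin{equation}\label{eq:lowerS}
\Sigma\ge c\lambda^2N.
\end{equation}

\emph{Upper bound.} Apply the surgery to $\cE$. Fix $a,b$ and a configuration in which $a\lr b$, and write $\Piv(a,b)=(f_1,\dots,f_n)$. Suppose that this configuration belongs to $\cE(x,a,y,b)^{xy}$, where $d(x,y)\le R_2$, and that the junction is $f_i$. Put $s=s_1+s_2+R_2$. By \eqref{eq:concat} and conditions (2) and (3),
\[
\Phi(f_1,\dots,f_i)\le s\qquad\text{and}\qquad\Psi_{\mathrm{id}}(f_n,f_{n-1},\dots,f_{i+1})\le s.
\]
Suppose that two indices $i<j$ both satisfy these inequalities, and let $k$ be the number of edges among $f_{i+1},\dots,f_j$ that meet $U$. The first inequality for $j$ and the second for $i$ give
\[
2\kappa(j-i)-k\le s\qquad\text{and}\qquad k-\kappa(j-i)\le s.
\]
Hence $j-i\le2s/\kappa$. The configuration can therefore arise from at most $M^{2R_2+2}(1+2s/\kappa)$ pairs $(x,y)$.

Let $\psi(b)=\max\{J(y,b):d(y,A)\le R_2\}$. Then $0\le\psi\le1$ and $\sum_b\psi(b)\le M^{R_2+1}N^2$. Write $C_2$ for constants depending only on $\alpha$ and $M$. By \eqref{eq:surgery}, the preceding count, and Lemma~\ref{lem:profile}(a) with $k=M^{R_2+1}N$,
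\[
\Sigma\le C_2\sum_{a\in A}T\psi(a)\le C_2\lambda N^{1+\beta}.
\]

Comparing with \eqref{eq:lowerS} gives $\lambda\le C_2N^\beta$, so $t^\alpha N\le C_2$. By the choice of $t$, the asserted bound on level sets holds for every $p\in[1/2M,p_c)$. This interval is nonempty because $p_c\ge1/M$. Finally $\tau_p\uparrow\tau_{p_c}$ as $p\uparrow p_c$, so the bound also holds at $p_c$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:locality}}

The remaining steps are known arguments, which we include in order to check that the constants are uniform. In this section $c$ and $C$ depend only on $M$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $d_0=d(4/3)$, and let $T_p$ be the matrix with entries $\tau_p(x,y)$. Theorem~\ref{thm:levels} gives $\|\tau_{p_c}(o,\cdot)\|_{7/5}\le C$. Two applications of Young's inequality give $\|T_{p_c}^3(o,\cdot)\|_7\le C$. In particular $\nabla_{p_c}=T_{p_c}^3(o,o)\le C$. It also follows that there is a vertex $y$ with $R:=d(o,y)\le C$ and $T_{p_c}^3(o,y)\le1/2$.

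We bound $\chi_p$ following Aizenman and Newman \cite{AN}. Let $p_c/2\le p<p_c$. The BK inequality gives
\[
\Def(o,a;y,z)\le\sum_v\bP_p(o\lr a,\ o\lr v)\,\tau_p(y,v)\tau_p(v,z)\le\sum_{u,v}\tau_p(o,u)\tau_p(u,a)\tau_p(u,v)\tau_p(y,v)\tau_p(v,z).
\]
Summing over $a$ and $z$ yields $\sum_{a,z}\bP_p(o\lr a,\ y\lr z,\ o\nlr y)\ge\chi_p^2/2$. The surgery of Section~\ref{sec:levels} makes one of the $R$ edges of a fixed geodesic pivotal for $a\lr z$. By Russo's formula and mass transport, with the edges of $\Piv(a,z)$ oriented from $a$ to $z$,
\[
p\frac{d\chi_p}{dp}=\sum_{e:\,e^-=o}\ \sum_{a,z}\bP_p\bigl(e\in\Piv(a,z)\bigr)\ge\frac{p^R\chi_p^2}{2R}.
\]
Since $p\ge1/2M$, integrating up to $p_c$ gives $\chi_p\le C/(p_c-p)$. The same bound for $p<p_c/2$ follows by monotonicity.

For the volume tail we use the relative entropy method of \cite{DM,HutTri}. First note that $1-p_c\ge c$. Indeed, $\tau_{p_c}(o,x)\ge p_c^{d(o,x)}$, while $\tau_{p_c}(o,x)\ge1/2$ for at most $C$ vertices $x$. Now explore $K_o$ one edge at a time, until it is exhausted or $n$ vertices have been found. Under $\bP_p$ the expected number of queries is at most $M\chi_p$. By the chain rule, the relative entropy of the law of this exploration at $p$ with respect to its law at $p_c$ is at most
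\[
\frac{M\chi_p(p_c-p)^2}{p_c(1-p_c)}\le C(p_c-p).
\]
For probability measures $\nu,\nu'$ and any event $\mathcal A$, the quantity $(\sqrt{\nu(\mathcal A)}-\sqrt{\nu'(\mathcal A)})^2$ is at most their relative entropy. Hence
\[
\bP_{p_c}(|K_o|\ge n)\le2\bP_p(|K_o|\ge n)+C(p_c-p)\le\frac{C}{n(p_c-p)}+C(p_c-p).
\]
Take $p_c-p=p_c/(2\sqrt n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:locality}]
Write $p_i=p_c(G_i)$ and suppose that $p_1>p_2$. We first bound the critical one-arm probability on $G_1$, by the recursion of Kozma and Nachmias \cite{KN}. Let $H(r)$ be the supremum, over subgraphs of $G_1$ and starting vertices, of the probability at $p_1$ that the cluster reaches intrinsic distance $r$.

A cluster with at most $\varepsilon r^2$ vertices has an intrinsic sphere, of radius between $r$ and $2r$, with at most $\varepsilon r$ vertices. Explore up to the first such sphere. For the cluster to reach distance $3r$, it must have reached distance $r$, and one of these vertices must continue for a further distance $r$ in the unexplored graph. By Theorem~\ref{thm:main},
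\[
H(3r)\le\varepsilon rH(r)^2+\frac{C}{r\sqrt\varepsilon}.
\]
Choose $a\ge1$ so large that $3(1+C)a^{2/3}\le a$, and take $\varepsilon=a^{-4/3}$. Induction gives $H(3^k)\le a3^{-k}$, and so $H(r)\le3a/r$ for all $r\geq1$.

Let $R=R(G_1,G_2)$. The mean-field lower bound on the percolation probability \cite{DCT}, together with the isomorphism between the balls of radius $R$, gives
\[
p_1-p_2\le\bP^{G_2}_{p_1}(|K_o|=\infty)\le\bP^{G_1}_{p_1}(K_o\text{ reaches distance }R\text{ from }o)\le\frac{3a}{R}.\qedhere
\]
\end{proof}

\section{Closing remarks}

\begin{remark}
We have not proved Conjecture~\ref{conj} for graphs with $6<\dim G\le d_0$, and we have not computed $d_0$. The obstacle is in Lemma~\ref{lem:structure}. When the subgroup found there has finite index, our argument yields only a bound on the dimension, which depends on the constant in \eqref{eq:A} and is far from $6$. For Euclidean lattices of moderate dimension, see \cite{FH,BR}. The constants $C(M)$ also inherit the ineffectiveness of the structure theorems in Section~\ref{sec:groups}.
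\end{remark}

\begin{remark}
The proof of Corollary~\ref{cor:locality} uses the dimension and unimodularity hypotheses only for the graph with the larger critical probability. We do not claim that the rate $1/R$ is optimal.
\end{remark}

\begin{remark}
Theorem~\ref{thm:levels} does not imply that $T_{p_c}$ is bounded on $\ell^2(V)$, as proved for nonamenable graphs in \cite{OAInon}. Such boundedness is false for amenable graphs, where the operator norm of $T_p$ equals $\chi_p$.
\end{remark}

\end{document}
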